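\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\MCP}{{\sf MCP}}
\newcommand{\Ch}{{\sf Ch}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\ppi}{{\boldsymbol\pi}}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\probt}{\mathscr P_2(X)}
\newcommand{\probi}{\mathscr P_\infty(X)}
\newcommand{\geo}{{\rm Geo}}
\newcommand{\gopt}{{\rm OptGeo}}
\newcommand{\e}{{\rm e}}

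\title{Optimal maps and exponentiation on infinitesimally strictly convex spaces with Ricci curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Brenier--McCann theorem holds on every $\CD^*(K,N)$ space whose tangent norm is strictly convex almost everywhere. In particular, these spaces are essentially non-branching. We also give a version for $N=\infty$, and we characterize the classes of essentially non-branching $\CD(K,N)$ spaces which are stable under limits and blow-ups.
\end{abstract}

\tableofcontents

\section{Introduction}

The theorems of Brenier \cite{Brenier} and McCann \cite{McCann} say that, on $\R^d$ and on Riemannian manifolds, an absolutely continuous measure can be moved optimally to a given target in only one way: each point follows a single geodesic. It is natural to ask which of the $\CD(K,N)$ spaces of Lott--Villani \cite{LV} and Sturm \cite{Sturm} share this property. Not all of them do. Uniqueness fails in $\R^2$ with the maximum norm, and even optimal maps may fail to exist \cite{Magnabosco}.

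Gigli, Rajala and Sturm \cite{GRS} proved the theorem on $\RCD^*(K,N)$ spaces. Their starting point is the result of \cite{RS} that a space is essentially non-branching if the entropy is $K$-convex along \emph{all} Wasserstein geodesics. On $\RCD$ spaces this strong convexity comes from the evolution variational inequality for the heat flow \cite{DS,AGS2}, and that inequality forces the space to be infinitesimally Hilbertian. Later, Deng \cite{Deng} showed that $\RCD(K,N)$ spaces do not branch at all.

Outside the Riemannian class, essential non-branching has mostly been taken as a hypothesis. It is the standing assumption for optimal maps \cite{CM,Kell}, for the localization technique \cite{CMiso} and for the globalization theorem \cite{CMil,Li}. It concerns all optimal plans at once, and is hard to verify. The available substitutes strengthen the curvature condition itself, as in \cite{Schultz,HL}.

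A finite dimensional normed space satisfies the Brenier--McCann theorem exactly when its norm is strictly convex. A $\CD^*(K,N)$ space has, by Cheeger's theorem \cite{Cheeger}, a normed tangent space $T_xX$ at almost every point. It is called \emph{infinitesimally strictly convex} \cite{GigliMem} if almost all these norms are strictly convex. Our main result is that this first order condition is enough.

\begin{theorem}[Optimal maps]\label{thm:maps}
Let $K\in\R$, $N\in[1,\infty)$ and let $(X,\sfd,\mm)$ be an infinitesimally strictly convex $\CD^*(K,N)$ space. If $\mu,\nu\in\probt$ and $\mu\ll\mm$, then $\gopt(\mu,\nu)$ has exactly one element $\ppi$. It is induced by a map, it is concentrated on a non-branching set of geodesics, and $(\e_t)_\sharp\ppi\ll\mm$ for $t\in[0,1)$. In particular, $X$ is essentially non-branching.
\end{theorem}

No modulus of convexity is required, and the norm is only measurable in $x$. The results quoted above therefore apply to all these spaces. As in \cite{GRS}, the theorem gives a meaning to $\exp(-t\nabla\varphi)$.

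\begin{theorem}[Exponentiation]\label{thm:exp}
Let $X$ be as in Theorem \ref{thm:maps}, let $\varphi$ be $c$-concave for $c=\sfd^2/2$, and let $\Omega$ be the interior of $\{\varphi>-\infty\}$. Then $\mm$-a.e.\ $x\in\Omega$ is the starting point of one and only one geodesic ending in $\partial^c\varphi(x)$.
\end{theorem}

The core of the argument does not use the dimension bound. For $N=\infty$ we need the cotangent norm to be uniformly smooth at almost every point, with a modulus that may depend on the point. We call such spaces \emph{infinitesimally smooth}, see Definition \ref{def:smooth}. For $N<\infty$ this is the hypothesis of Theorem \ref{thm:maps}.

\begin{theorem}[Optimal maps without dimension bound]\label{thm:inf}
Let $(X,\sfd,\mm)$ be an infinitesimally smooth $\CD(K,\infty)$ space and let $\mu,\nu\in\probt$ be absolutely continuous. Then there is only one optimal coupling of $\mu$ and $\nu$, and it is induced by a map.
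\end{theorem}

Essential non-branching is not preserved by limits. Ambrosio \cite[Section 9]{AmbrosioICM} asked for a stable class of essentially non-branching spaces larger than the Riemannian one. Han and Liu \cite{HL} recently found such classes by means of an entropy inequality for barycenters with a small error. The smallness bounds the defect of the cotangent norms in the parallelogram law. In finite dimension, Theorem \ref{thm:maps} leads to a complete answer among the classes which are invariant under blow-up.

Let $\omega:(0,1]\to[0,4]$ satisfy $\omega(0^+)=0$. Denote by $\mathcal S(K,N,\omega)$ the class of $\CD(K,N)$ spaces whose Cheeger energy satisfies
\begin{equation}\label{eq:class}
\Ch(f+\eps g)+\Ch(f-\eps g)-2\Ch(f)\le\eps\,\omega(\eps)\big(\Ch(f)+\Ch(g)\big)
\end{equation}
for all $f,g\in W^{1,2}(X)$ and $\eps\in(0,1]$. For $\omega(\eps)=2\eps$ it contains the $\RCD(K,N)$ spaces, and every strictly convex finite dimensional normed space lies in one of these classes. Call a class \emph{stable} if it is closed under pointed measured Gromov--Hausdorff limits, for any choice of base points, and under the rescalings $(X,\lambda\sfd,c\,\mm)$ with $\lambda\ge1$, $c>0$.

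\begin{theorem}[Stable classes]\label{thm:stable}
Let $K\le0$ and $N\in(1,\infty)$. Each class $\mathcal S(K,N,\omega)$ is stable and consists of essentially non-branching spaces. Conversely, every stable class of essentially non-branching $\CD(K,N)$ spaces is contained in $\mathcal S(K,N,\omega)$ for some $\omega$.
\end{theorem}

The same proof shows that essential non-branching passes from the blow-ups of a space to the space itself.

\begin{corollary}\label{cor:tangent}
Let $(X,\sfd,\mm)$ be a $\CD(K,N)$ space, $N\in(1,\infty)$. If at $\mm$-a.e.\ point at least one measured Gromov--Hausdorff tangent is essentially non-branching, then $X$ is essentially non-branching.
\end{corollary}

Two points remain open. We do not prove that a single essentially non-branching $\CD(K,N)$ space must be infinitesimally strictly convex. For $N=\infty$, we do not exclude that the optimal coupling is also realized by a geodesic through measures of infinite entropy.

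The new step is a proof of strong convexity that does not use the heat flow. Given $\mu_0,\mu_1$ and a Lipschitz function $g$, we minimize
\[
\frac{W_2^2(\mu,\mu_0)}{2s}+\frac{W_2^2(\mu,\mu_1)}{2(1-s)}+\eps\,\Ent(\mu)+\eps\int g\,\d\mu .
\]
The logarithm of the density of the minimizer is a combination of $g$ and two Kantorovich potentials. Hence we can differentiate the entropy along both geodesics leaving the minimizer. We find the $\CD$ inequality up to an error, which is a second difference of the cotangent norm divided by $\eps$. This error vanishes as $\eps\to0$, and by varying $g$ we reach every intermediate point of finite entropy.

Several ingredients have known sources. Barycenters penalized by the entropy were studied in $\R^d$ in \cite{BCP,CEK}. The way we differentiate along geodesics comes from \cite{AGS2,AGMR,GigliMem}. The passage from strong convexity to uniqueness adapts the $\log2$ arguments of \cite{Gigli12,RS}, and the passage to singular targets follows \cite{GRS}. The submetries of \cite{CKS} are also used in \cite{HL} to obtain information on cotangent norms.

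\section{Preliminaries}

Throughout, $(X,\sfd)$ is complete and separable, and $\mm$ is a Borel measure with full support which is finite on bounded sets. We fix $o\in X$ and write $|x|:=\sfd(x,o)$. Lowering $K$ if necessary, we assume $K\le0$. The set of probability measures with bounded support and bounded density is denoted by $\probi$.

Let $\geo(X)$ be the space of constant speed minimizing geodesics on $[0,1]$, with evaluation maps $\e_t$. Then $\gopt(\mu,\nu)$ is the set of probability measures $\ppi$ on $\geo(X)$ such that $(\e_0,\e_1)_\sharp\ppi$ is an optimal coupling of $\mu$ and $\nu$ for the cost $\sfd^2$. Optimality is preserved by passing to normalized sub-plans, by restricting to time intervals and by reversing time. The plan $\ppi$ is \emph{induced by a map} if $\gamma$ is $\ppi$-a.e.\ a Borel function of $\gamma_0$. A set of geodesics is \emph{non-branching} if two of its elements which agree on some $[0,t]$, $t>0$, are equal. The space is \emph{essentially non-branching} if every optimal plan between absolutely continuous measures is concentrated on such a set.

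We often split a plan in the following way. Let $Y,Z$ be Borel maps into Polish spaces, $E$ a Borel set and $p(y):=\ppi(Z\in E\,|\,Y=y)$. The measures
\begin{equation}\label{eq:split}
(1-p(Y))\,\mathbf 1_{\{Z\in E\}}\,\ppi,\qquad\qquad p(Y)\,\mathbf 1_{\{Z\notin E\}}\,\ppi
\end{equation}
are bounded by $\ppi$. They have the same $Y$-marginal, of mass $\int p(1-p)\,\d Y_\sharp\ppi$, and their $Z$-marginals are mutually singular. If $Z$ is not a.e.\ a function of $Y$, then $E$ can be chosen so that this mass is positive.

Put $\Ent(\rho\mm):=\int\rho\log\rho\,\d\mm$, and $\Ent(\mu):=+\infty$ if $\mu\not\ll\mm$. By Jensen's inequality, $\Ent(\mu)\ge-\log\mm(B)$ if $\mu$ is concentrated on $B$. The space is $\CD(K,\infty)$ if any $\mu_0,\mu_1\in\probt$ of finite entropy are joined by a $W_2$-geodesic with
\begin{equation}\label{eq:cd}
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\,\Ent(\mu_1)-\frac K2t(1-t)W_2^2(\mu_0,\mu_1)\qquad\forall t\in[0,1].
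\end{equation}
In this case $\tilde\mm:=ce^{-A|x|^2}\mm$ is a probability measure for suitable $A,c>0$ \cite{Sturm}, and
\begin{equation}\label{eq:ent}
\Ent(\mu)=\Ent(\mu\,|\,\tilde\mm)-A\int|x|^2\,\d\mu+\log c .
\end{equation}
The relative entropy $\Ent(\cdot\,|\,\tilde\mm)$ is non-negative and has weakly compact sublevels. So $\Ent$ is $W_2$-lower semicontinuous. Moreover, a family with bounded entropies and second moments is tight, and its densities are equi-integrable on bounded sets.

\begin{theorem}[{\cite[Theorem 4.2]{AGMR}}]\label{thm:good}
Let $X$ be $\CD(K,\infty)$, $\mu_1\in\probi$ and $\mu_0\le Ce^{-a|x|^2}\mm$ with $a$ sufficiently large. Then some geodesic from $\mu_0$ to $\mu_1$ satisfies \eqref{eq:cd} and has uniformly bounded densities on an interval $[0,t_0]$, $t_0>0$.
\end{theorem}

We write $|Df|$ for the minimal weak upper gradient and $\Ch(f):=\frac12\int|Df|^2\,\d\mm$, see \cite{AGS1}. By locality, $|Df|$ is defined whenever $f$ is Lipschitz on bounded sets. For such $f$ we use two facts from \cite{AGS1}. First, $|Df|$ is bounded $\mm$-a.e.\ by the ascending slope $\limsup_{y'\to y}(f(y')-f(y))^+/\sfd(y,y')$. Second, if the marginals of a geodesic plan $\ppi$ have uniformly bounded densities on $[0,r]$, then
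\begin{equation}\label{eq:wug}
|f(\gamma_r)-f(\gamma_0)|\le\sfd(\gamma_0,\gamma_1)\int_0^r|Df|(\gamma_u)\,\d u\qquad\text{for $\ppi$-a.e.\ }\gamma.
\end{equation}

\begin{definition}\label{def:smooth}
The space is \emph{infinitesimally smooth} if there are Borel functions $\omega_\eps:X\to[0,4]$, $\eps\in(0,1]$, with $\omega_\eps\to0$ $\mm$-a.e.\ as $\eps\downarrow0$, such that for all $f,g\in W^{1,2}(X)$
\begin{equation}\label{eq:smooth}
|D(f+\eps g)|^2+|D(f-\eps g)|^2-2|Df|^2\le\eps\,\omega_\eps\,\big(|Df|^2+|Dg|^2\big)\qquad\mm\text{-a.e.}
\end{equation}
\end{definition}

By locality, \eqref{eq:smooth} extends to functions which are Lipschitz on bounded sets.

For the definition of $\CD^*(K,N)$ we refer to \cite{BS}. These spaces include the $\CD(K,N)$ spaces, and they are proper, geodesic, locally doubling and $\CD(K,\infty)$. We need one more direct consequence of the definition. If $\mu_0,\mu_1\in\probi$ are supported in a set of diameter $D$, they are joined by a geodesic $\mu_t=\rho_t\mm$ which satisfies \eqref{eq:cd} and
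\begin{equation}\label{eq:renyi}
\int\rho_t^{1-\frac1N}\,\d\mm\ge(1-t)\,e^{-D\sqrt{|K|/N}}\int\rho_0^{1-\frac1N}\,\d\mm .
\end{equation}
Indeed, \eqref{eq:cd} is the limit as $N'\to\infty$ of the inequalities defining $\CD^*(K,N)$. For \eqref{eq:renyi} take $N'=N$, drop the term containing $\rho_1$ and use $\sinh(\lambda a)\ge\lambda e^{-a}\sinh a$.

A $\CD^*(K,N)$ space supports a local Poincar\'e inequality \cite{Rajala1}. By \cite{Cheeger}, it has a measurable cotangent bundle with finite dimensional normed fibers $(T_x^*X,|\cdot|_x)$, and $|Df|(x)=|\d f(x)|_x$ a.e. The dual $T_xX$ is strictly convex if and only if $|\cdot|_x^2$ is differentiable. We take the validity of this for $\mm$-a.e.\ $x$ as the definition of infinitesimal strict convexity. It agrees with the definition in \cite{GigliMem}, because every measurable covector field equals a differential outside a set of small measure \cite{David}.

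For a finite dimensional normed space $E$ put
\begin{equation}\label{eq:omega}
\omega_E(\eps):=\frac1\eps\max\Big\{|p+\eps q|^2+|p-\eps q|^2-2|p|^2\ :\ p,q\in E^*,\ |p|^2+|q|^2=1\Big\}\le4 .
\end{equation}
For fixed $p,q$ the difference quotient is monotone in $\eps$, by convexity. By Dini's theorem, $\omega_E(\eps)\downarrow0$ if $E$ is strictly convex. Taking $\omega_\eps(x):=\omega_{T_xX}(\eps)$, we see that \emph{an infinitesimally strictly convex $\CD^*(K,N)$ space is infinitesimally smooth}.

\section{The entropy of intermediate points}

In this section $X$ is a $\CD(K,\infty)$ space. Fix $\mu_0,\mu_1\in\probi$ and $s\in(0,1)$, and put $s_0:=s$, $s_1:=1-s$, $W:=W_2(\mu_0,\mu_1)$ and
\[
T(\mu):=\frac{W_2^2(\mu,\mu_0)}{2s_0}+\frac{W_2^2(\mu,\mu_1)}{2s_1}.
\]
We have $T\ge W^2/2$. Equality holds exactly at the \emph{$s$-intermediate points}, that is, when $W_2(\mu,\mu_i)=s_iW$ for $i=0,1$. For a bounded Lipschitz function $g$ and $\eps>0$, let
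\[
F_\eps(\mu):=T(\mu)+\eps\,\Ent(\mu)+\eps\int g\,\d\mu,\qquad\mu\in\probt .
\]
Choose $R\ge1$ such that $|x|\le R$ on the supports of $\mu_0,\mu_1$, and put $L:=2R/\min\{s_0,s_1\}$. Let $\mathscr L$ be the set of functions $\chi:X\to\R$ such that
\[
\chi(o)=0,\qquad|\chi(y)-\chi(y')|\le L(1+|y|+|y'|)\,\sfd(y,y'),\qquad\chi(y)\ge\tfrac12|y|^2-L|y| .
\]
It is convex, and it is compact and metrizable for pointwise convergence.

\begin{lemma}\label{le:gibbs}
For small $\eps$ the functional $F_\eps$ has a minimizer $\mu^\eps=\rho\mm$, and there are $\chi_0,\chi_1\in\mathscr L$ and $c\in\R$ with
\begin{equation}\label{eq:gibbs}
\eps\log\rho=c-\chi_0-\chi_1-\eps g .
\end{equation}
Moreover, for $i=0,1$ and any optimal coupling $\alpha$ of $\mu^\eps$ and $\mu_i$, $\alpha$-a.e.\ $(y,x)$ satisfies
\begin{equation}\label{eq:pot}
\chi_i(y')-\chi_i(y)\le\frac{\sfd^2(y',x)-\sfd^2(y,x)}{2s_i}\qquad\forall y'\in X .
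\end{equation}
\end{lemma}

\begin{proof}
Let $\eps A\le1/4$. Insert \eqref{eq:ent} in $F_\eps$ and absorb the second moment in the first transport cost. The new cost $\sfd^2(y,x)/2s_0-\eps A|y|^2$ is continuous, and for $x\in\supp\mu_0$ it is bounded below by $|y|^2/8-C$. Hence $F_\eps$ is weakly lower semicontinuous with tight sublevels, and it has a minimizer $\mu^\eps$.

For $\chi\in\mathscr L$ let $\chi^{(i)}(x):=\inf_y\{\sfd^2(y,x)/2s_i-\chi(y)\}\in[-\infty,|x|^2/2s_i]$. If $a$ is bounded, the function $y\mapsto\inf_{x\in\supp\mu_i}\{\sfd^2(y,x)/2s_i-a(x)\}$ belongs to $\mathscr L$ after subtracting its value at $o$. So Kantorovich duality gives
\begin{equation}\label{eq:dual}
\frac{W_2^2(\mu,\mu_i)}{2s_i}=\sup_{\chi\in\mathscr L}\Big\{\int\chi\,\d\mu+\int\chi^{(i)}\,\d\mu_i\Big\}.
\end{equation}
Thus $F_\eps(\mu)=\sup_{\mathscr L\times\mathscr L}\Lambda(\mu,\cdot,\cdot)$, where
\[
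\Lambda(\mu,\chi_0,\chi_1):=\eps\,\Ent(\mu)+\int(\chi_0+\chi_1+\eps g)\,\d\mu+\sum_{i=0,1}\int\chi_i^{(i)}\,\d\mu_i .
\]
On measures of finite entropy $\Lambda$ takes values in $[-\infty,\infty)$ and is convex in $\mu$. It is concave in $(\chi_0,\chi_1)$, and upper semicontinuous by dominated convergence and Fatou's lemma. The minimax theorem, in the extended-valued form \cite[Theorem 2.4.1]{AH}, gives $\chi_0,\chi_1\in\mathscr L$ such that
\[
\min F_\eps=\inf_\mu\Lambda(\mu,\chi_0,\chi_1)\le\Lambda(\mu^\eps,\chi_0,\chi_1)\le F_\eps(\mu^\eps)=\min F_\eps .
\]
Both inequalities are therefore equalities.

Since $\chi_0+\chi_1\ge|y|^2-2L|y|$, the measure $e^{-(\chi_0+\chi_1)/\eps-g}\mm$ is finite and has Gaussian tails. Up to a constant, $\Lambda(\cdot,\chi_0,\chi_1)$ is $\eps$ times the entropy relative to its normalization. So the first equality gives \eqref{eq:gibbs}. The second says that $\chi_i$ attains the supremum in \eqref{eq:dual} for $\mu=\mu^\eps$. Then $\chi_i(y)+\chi_i^{(i)}(x)=\sfd^2(y,x)/2s_i$ for $\alpha$-a.e.\ $(y,x)$, which implies \eqref{eq:pot}.
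\end{proof}

The next estimate is the key to all our results. It holds on every $\CD(K,\infty)$ space.

\begin{proposition}\label{prop:key}
For small $\eps$, with $W_i:=W_2(\mu^\eps,\mu_i)$, we have
\begin{equation}\label{eq:key}
\Ent(\mu^\eps)\le s_1\Ent(\mu_0)+s_0\Ent(\mu_1)-\frac K2\big(s_1W_0^2+s_0W_1^2\big)+s_0s_1\mathcal R_\eps,
\end{equation}
where
\[
\mathcal R_\eps:=\frac1{2\eps}\int\Big(|D(\chi_0+\eps g)|^2+|D(\chi_0-\eps g)|^2-2|D\chi_0|^2\Big)\,\d\mu^\eps .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:gibbs}, $\rho\le C_\eps e^{-|y|^2/2\eps}$. For small $\eps$ we can thus choose $\ppi^i\in\gopt(\mu^\eps,\mu_i)$ whose marginals $\mu^i_r:=(\e_r)_\sharp\ppi^i$ are as in Theorem \ref{thm:good}. For $f$ in the linear span of $\chi_0,\chi_1,g$ and the constants, put
\[
\delta_i^rf:=\frac1{s_ir}\int\big(f(\gamma_r)-f(\gamma_0)\big)\,\d\ppi^i(\gamma),\qquad H(f):=\frac12\int|Df|^2\,\d\mu^\eps,\qquad E_i:=\frac{W_i^2}{2s_i^2}.
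\]
All limits below are for $r\downarrow0$. We claim that
\begin{align}
&\limsup\delta_i^r\chi_i\le-2E_i,\qquad H(\chi_i)\le E_i,\label{eq:a}\\
&\limsup|\delta_i^rf|\le E_i+H(f),\label{eq:b}\\
&\limsup\delta_i^r\log\rho\le\frac1{s_i}\Big(\Ent(\mu_i)-\Ent(\mu^\eps)-\frac K2W_i^2\Big).\label{eq:c}
\end{align}

Apply \eqref{eq:pot} with $(y,x)=(\gamma_0,\gamma_1)$. The choice $y'=\gamma_r$ gives $\delta_i^r\chi_i\le-(2-r)E_i$. Letting $y'\to\gamma_0$ shows that the ascending slope of $\chi_i$ at $\gamma_0$ is at most $\sfd(\gamma_0,\gamma_1)/s_i$. This proves \eqref{eq:a}.

By \eqref{eq:wug} and Young's inequality, for small $r$
\[
|\delta_i^rf|\le E_i+\frac1{2r}\int_0^r\!\!\int|Df|^2\,\d\mu^i_u\,\d u .
\]
As $u\downarrow0$ the measures $\mu^i_u$ converge to $\mu^\eps$ in $W_2$ with uniformly bounded densities, and $|Df|^2\le C(1+|y|^2)$. So the inner integral converges to $2H(f)$, and \eqref{eq:b} follows.

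Finally, $\Ent(\mu^i_r)\ge\int\log\rho\,\d\mu^i_r$, because the entropy of $\mu^i_r$ relative to $\mu^\eps$ is non-negative. Hence $s_ir\,\delta_i^r\log\rho\le\Ent(\mu^i_r)-\Ent(\mu^\eps)$, and \eqref{eq:cd} gives \eqref{eq:c}.

We now group the terms of \eqref{eq:gibbs} in two different ways:
\[
\eps\log\rho=c-\chi_1-(\chi_0+\eps g)=c-2\chi_0-\chi_1+(\chi_0-\eps g).
\]
Using the first along $\ppi^1$ and the second along $\ppi^0$, we get from \eqref{eq:a} and \eqref{eq:b}
\begin{align*}
\eps\liminf\delta_1^r\log\rho&\ge2E_1-\big(E_1+H(\chi_0+\eps g)\big),\\
\eps\liminf\delta_0^r\log\rho&\ge4E_0-\big(E_0+H(\chi_1)\big)-\big(E_0+H(\chi_0-\eps g)\big).
\end{align*}
Since $E_i\ge H(\chi_i)$, the sum of the right hand sides is at least
\[
2H(\chi_0)-H(\chi_0+\eps g)-H(\chi_0-\eps g)=-\eps\mathcal R_\eps .
\]
Combine this with \eqref{eq:c} and multiply by $s_0s_1/\eps$ to obtain \eqref{eq:key}.
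\end{proof}

\begin{theorem}[Strong convexity]\label{thm:strong}
Let $X$ be an infinitesimally smooth $\CD(K,\infty)$ space and $\mu_0,\mu_1\in\probi$. Then every $s$-intermediate point $\bar\mu$ of finite entropy satisfies
\[
\Ent(\bar\mu)\le b:=(1-s)\Ent(\mu_0)+s\,\Ent(\mu_1)-\frac K2s(1-s)W^2 .
\]
\end{theorem}

\begin{proof}
All $s$-intermediate points are concentrated on one ball $B$. Let $\mathscr M$ be the set of those with entropy at most $b$. It is non-empty by \eqref{eq:cd}, convex and weakly compact. Suppose that $\bar\mu\notin\mathscr M$. By the Hahn--Banach theorem, some bounded Lipschitz function $g$ strictly separates $\bar\mu$ from $\mathscr M$. After multiplying $g$ by a constant,
\begin{equation}\label{eq:sep}
\int g\,\d\mu-\int g\,\d\bar\mu>\Ent(\bar\mu)+\log\mm(B)\qquad\forall\mu\in\mathscr M .
\end{equation}
Let $\mu^\eps$ be the minimizers for this $g$. The inequality $F_\eps(\mu^\eps)\le F_\eps(\bar\mu)$ reads
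\begin{equation}\label{eq:comp}
\frac1\eps\Big(T(\mu^\eps)-\frac{W^2}2\Big)+\Ent(\mu^\eps)+\int g\,\d\mu^\eps\le\Ent(\bar\mu)+\int g\,\d\bar\mu .
\end{equation}
Together with \eqref{eq:ent}, it shows that the second moments and the entropies of $\mu^\eps$ stay bounded as $\eps\downarrow0$, and that $T(\mu^\eps)\to W^2/2$. Along a sequence, $\mu^\eps$ converges weakly to some $\mu^*$. By lower semicontinuity, $\mu^*$ is an $s$-intermediate point and $W_2(\mu^\eps,\mu_i)\to W_2(\mu^*,\mu_i)=s_iW$.

Optimal couplings of $\mu^\eps$ and $\mu_0$ then converge, along a subsequence, together with their costs. As $\mu_0$ has bounded support, $|y|^2$ is uniformly integrable with respect to the $\mu^\eps$. In particular $\mu^\eps\to\mu^*$ in $W_2$.

Since $|D\chi_0|\le L(1+2|y|)$, inequality \eqref{eq:smooth} gives
\[
\mathcal R_\eps\le C\int\omega_\eps(y)\,(1+|y|^2)\,\d\mu^\eps(y),
\]
with $C$ independent of $\eps$. The right hand side tends to $0$. Indeed, the part outside a large ball is uniformly small. On the ball, $\omega_\eps$ is bounded and tends to $0$ a.e., while the densities of $\mu^\eps$ are equi-integrable.

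Passing to the limit in \eqref{eq:key} we find $\Ent(\mu^*)\le b$, so $\mu^*\in\mathscr M$. Passing to the limit in \eqref{eq:comp} and using $\Ent(\mu^*)\ge-\log\mm(B)$, we contradict \eqref{eq:sep}.
\end{proof}

\section{Exponentiation and optimal maps}

Call a plan $\ppi\in\gopt(\mu_0,\mu_1)$ \emph{regular} if $\mu_0,\mu_1\in\probi$ and all the marginals $\mu_t:=(\e_t)_\sharp\ppi$ have finite entropy. Normalized restrictions of regular plans are regular. So is the average of two regular plans, provided it is optimal.

\begin{proposition}\label{prop:reg}
On an infinitesimally smooth $\CD(K,\infty)$ space, any $\mu_0,\mu_1\in\probi$ are joined by exactly one regular plan, and this plan is induced by a map.
\end{proposition}

\begin{proof}
Existence follows from \eqref{eq:cd}. It is enough to show that every regular plan $\ppi$ is induced by a map, since the average of two different ones with the same end marginals would not be. Constants below may depend on $\ppi$.

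\emph{Step 1: entropy of sub-plans.} Let $w\in(0,1]$ and let $\ppi'\le\ppi/w$ be a probability measure with marginals $\mu'_t$. Theorem \ref{thm:strong} and Jensen's inequality give
\begin{equation}\label{eq:osc}
-C\le\Ent(\mu'_t)\le C+\log(1/w)\qquad\forall t\in[0,1].
\end{equation}
Take for $\ppi'$ the normalized restriction of $\ppi$ to $\{\gamma_t\in B\}$, so that $w=\mu_t(B)$ and $\Ent(\mu_t')\ge-\log\mm(B)$. We get $\mu_t(B)\le e^C\mm(B)$ for every Borel set $B$. Hence all marginals of $\ppi$, and of any $\ppi'$ as above, belong to $\probi$.

Theorem \ref{thm:strong} now applies on every subinterval, so $t\mapsto\Ent(\mu'_t)+Ct^2$ is convex. Being lower semicontinuous, it is continuous on $[0,1]$. By \eqref{eq:osc} it is Lipschitz on $[\delta,1-\delta]$, with constant $C_\delta(1+\log(1/w))$.

Given two probability measures $\ppi^1,\ppi^2\le\ppi/w$ with marginals $\mu^1_t,\mu^2_t$, the function
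\[
J(t):=\frac{\Ent(\mu^1_t)+\Ent(\mu^2_t)}2-\Ent\Big(\frac{\mu^1_t+\mu^2_t}2\Big)
\]
has the same continuity and Lipschitz properties. It equals $0$ when $\mu^1_t=\mu^2_t$, and $\log2$ when $\mu^1_t\perp\mu^2_t$.

\emph{Step 2: for $t\in(0,1)$, $\gamma$ is a function of $\gamma_t$.} For $0<t<t'<1$ put
\[
D(t,t'):=\inf\big\{\ppi\big(\gamma_{t'}\ne G(\gamma_t)\big)\ :\ G:X\to X\text{ Borel}\big\}.
\]
Composing maps shows that $D(t,t'')\le D(t,t')+D(t',t'')$. Suppose that $D(t,t')=c>0$. Then for every $n$ there is an interval $[r,r']\subset[t,t']$ of length at most $1/n$ with $D(r,r')\ge c/n$.

Let $\alpha_y$ be the law of $\gamma_{r'}$ given $\gamma_r=y$, and $\eta:=\int\alpha_y\otimes\alpha_y\,\d\mu_r(y)$. Choose $G(y)$ at random with law $\alpha_y$. Then the probability that $\gamma_{r'}\neq G(\gamma_r)$ is the mass of $\eta$ off the diagonal, so this mass is at least $c/n$. Take a finite Borel partition of $X$ such that the pairs lying in different cells have $\eta$-measure at least $4c/5n$. Let $E$ be a union of cells, each included independently with probability $1/2$. For some outcome,
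\[
\int\alpha_y(E)\big(1-\alpha_y(E)\big)\,\d\mu_r(y)=\eta\big(E\times(X\setminus E)\big)\ge\frac c{5n}.
\]
Apply \eqref{eq:split} with $Y=\e_r$, $Z=\e_{r'}$ and normalize. We obtain $\ppi^1,\ppi^2\le(5n/c)\ppi$ with $J(r)=0$ and $J(r')=\log2$. By Step 1,
\[
\log2\le\frac Cn\Big(1+\log\frac{5n}c\Big),
\]
where $C$ does not depend on $n$. This fails for large $n$.

Thus $\gamma_{t'}$ is a function of $\gamma_t$. Reversing time, the same holds for $0<t'<t$. The claim follows by taking $t'$ rational.

\emph{Step 3: $\gamma$ is a function of $\gamma_0$.} Otherwise \eqref{eq:split}, with $Y=\e_0$ and $Z$ the identity, gives mutually singular $\ppi^1,\ppi^2\le\ppi/w$ with the same initial marginal. By Step 2, for $t\in(0,1)$ the map $\e_t$ is injective on a set of full $\ppi$-measure, so $\mu^1_t\perp\mu^2_t$. Then $J(0)=0$ and $J=\log2$ on $(0,1)$, against the continuity of $J$.
\end{proof}

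We shall use Proposition \ref{prop:reg} in the following form.
\begin{equation}\label{eq:use}
\parbox{0.85\textwidth}{\emph{Two regular plans with the same initial marginal and with optimal average are equal.}}
\end{equation}
Indeed, both are concentrated on the graph of the map which induces their average.

\begin{proof}[Proof of Theorem \ref{thm:inf}]
Again it suffices to show that every optimal coupling $\alpha$ of $\mu$ and $\nu$ is induced by a map. Suppose that $\alpha$ is not. Restrict it to the pairs $(x,y)$ for which $|x|$, $|y|$ and the two densities are at most $M$. For large $M$, the restriction is still not induced by a map.

By \eqref{eq:split} we find normalized sub-couplings $\alpha^1,\alpha^2$ of $\alpha$ with the same first marginal $\mu'\in\probi$ and different second marginals $\nu^1,\nu^2\in\probi$. Let $\ppi^i$ be the regular plan from $\mu'$ to $\nu^i$. The average of $\ppi^1,\ppi^2$ has the same end marginals and the same cost as the optimal coupling $(\alpha^1+\alpha^2)/2$, so it is optimal. This contradicts \eqref{eq:use}.
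\end{proof}

In the rest of this section $X$ is an infinitesimally strictly convex $\CD^*(K,N)$ space. The remaining arguments follow \cite{GRS}, with Proposition \ref{prop:reg} in place of the theorem of \cite{RS}.

\begin{lemma}\label{le:dens}
Let $\mu\le C\mm$ and $\nu$ be probability measures with bounded supports. Then some $\ppi\in\gopt(\mu,\nu)$ satisfies $(\e_t)_\sharp\ppi\le C'(1-t)^{-N}\mm$ for all $t\in[0,1)$. The constant $C'$ depends only on $C,K,N$ and on an upper bound $D$ for the diameter of $\supp\mu\cup\supp\nu$.
\end{lemma}

\begin{proof}
Assume first that $\nu\in\probi$, and let $\ppi$ be the regular plan. Let $B$ be a Borel set with $w:=\ppi(\gamma_t\in B)>0$, and let $\ppi'$ be the normalized restriction of $\ppi$ to $\{\gamma_t\in B\}$. It is the only regular plan between its end marginals, so its densities $\rho'_t$ satisfy \eqref{eq:renyi}. Since $\rho_0'\le C/w$, Jensen's inequality gives
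\[
\mm(B)^{\frac1N}\ge\int(\rho_t')^{1-\frac1N}\,\d\mm\ge(1-t)\,e^{-D\sqrt{|K|/N}}\Big(\frac wC\Big)^{\frac1N}.
\]
This is the required bound, and it does not involve the density of $\nu$. For general $\nu$, approximate it weakly by measures in $\probi$ with uniformly bounded supports. As $X$ is proper, a subsequence of the plans converges, and both optimality and the bound pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
The set $\gopt(\mu,\nu)$ is non-empty because $X$ is geodesic. We show that each of its elements $\ppi$ is induced by a map, which also gives uniqueness. If not, then $\gamma_t$ is not a function of $\gamma_0$ for some $t$. Restricting in time we may assume $t=1$.

Truncating and splitting as in the proof of Theorem \ref{thm:inf}, we get two normalized sub-plans of $\ppi$ with the same initial marginal $\mu'\in\probi$ and with different, boundedly supported final marginals $\nu^1,\nu^2$. Let $\ppi^i\in\gopt(\mu',\nu^i)$ be given by Lemma \ref{le:dens}. As before, their average is optimal. For every $r<1$ their restrictions to $[0,r]$ are regular, hence equal by \eqref{eq:use}. Letting $r\uparrow1$ gives $\nu^1=\nu^2$, a contradiction.

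Next, write $\ppi$ as a countable sum of restrictions with bounded support and bounded initial density. By uniqueness, each of them, once normalized, is the plan of Lemma \ref{le:dens}. Hence $(\e_t)_\sharp\ppi\ll\mm$ for $t<1$.

For $t\in(0,1)$ we can then apply the first part of the proof to the restriction of $\ppi$ to $[t,1]$ and to its reversed restriction to $[0,t]$. It follows that $\gamma$ is a function of $\gamma_t$. So there is a set of full measure on which $\e_t$ is injective for all rational $t\in(0,1)$, and this set is non-branching.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
By \cite[Lemma 3.3]{GRS}, which holds in every proper geodesic space, $\varphi$ is locally Lipschitz on $\Omega$ and the sets $\partial^c\varphi(x)$, $x\in\Omega$, are non-empty and locally uniformly bounded. So the required geodesics exist, and those starting in a compact subset of $\Omega$ form a compact set.

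Suppose that uniqueness fails on a set of positive measure. By measurable selection there are a compact set $B\subset\Omega$ with $\mm(B)>0$ and Borel maps $G^1,G^2:B\to\geo(X)$ such that $G^1(x)\ne G^2(x)$ are both geodesics from $x$ to $\partial^c\varphi(x)$. Let $\mu$ be the normalized restriction of $\mm$ to $B$. The plan $\frac12(G^1_\sharp\mu+G^2_\sharp\mu)$ is optimal, because its end points lie in $\partial^c\varphi$. It is not induced by a map, which contradicts Theorem \ref{thm:maps}.
\end{proof}

\section{Stable classes}

A map $P:Y\to E$ is a \emph{submetry} if it sends each closed ball onto the closed ball with the same radius and the corresponding center. We use three known results on $\CD(K,N)$ spaces with $1<N<\infty$.
\begin{itemize}
\item[(A)] After normalizing the measures, pointed $\CD(K,N)$ spaces form a compact class, and the Cheeger energies Mosco-converge along convergent sequences \cite{LV,Sturm,GMS}.
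\item[(B)] For $\mm$-a.e.\ $x$, every Gromov--Hausdorff tangent of $X$ at $x$ admits a submetry onto the normed space $T_xX$ \cite[Section 7]{CKS}.
\item[(C)] If $X$ is essentially non-branching, every optimal coupling with absolutely continuous first marginal is induced by a map. This is proved in \cite{CM} under $\MCP(K,N)$, which follows from $\CD(K,N)$ by \cite{Rajala2}.
\end{itemize}

\begin{lemma}\label{le:sub}
If an essentially non-branching $\CD(K,N)$ space $Y$ admits a submetry $P$ onto a finite dimensional normed space $E$, then $E$ is strictly convex.
\end{lemma}

\begin{proof}
Otherwise there are distinct unit vectors $v_1,v_2\in E$ and a unit covector $\xi$ with $\xi(v_1)=\xi(v_2)=1$. Choose Borel maps $z_j:Y\to Y$ with $\sfd(y,z_j(y))=1$ and $P(z_j(y))=P(y)+v_j$. For $\mu\in\mathscr P_\infty(Y)$ consider the coupling $\frac12\sum_j({\rm id},z_j)_\sharp\mu$, whose cost is $1$. The function $\xi\circ P$ is $1$-Lipschitz, and its integrals against the two marginals differ by $1$. So the coupling is optimal. It is not induced by a map, which contradicts (C).
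\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The class $\mathcal S(K,N,\omega)$ is invariant under the rescalings, since $K\le0$ and $\Ch$ changes by a constant factor. Given $f,g$ on a limit space, take recovery sequences $f_n,g_n$ and write \eqref{eq:class} for them. The lower semicontinuity in (A), applied to $f_n\pm\eps g_n$, gives \eqref{eq:class} for $f,g$. So the class is stable.

We next localize \eqref{eq:class}. Let $\eta$ be Lipschitz with bounded support, and let $h_n:\R\to[0,1/n]$ be a sawtooth function with slopes $\pm1$. Apply \eqref{eq:class} to $\eta\,h_n(f)$ and $\eta\,h_n(g)$. By locality, $|Dh_n(f)|=|Df|$, $|Dh_n(g)|=|Dg|$ and
\[
\sum_\pm|D(h_n(f)\pm\eps h_n(g))|^2=\sum_\pm|D(f\pm\eps g)|^2\qquad\mm\text{-a.e.}
\]
The terms containing $|D\eta|$ are $O(1/n)$. Letting $n\to\infty$ we obtain \eqref{eq:smooth}, with $\omega_\eps\equiv\omega(\eps)$, integrated against $\eta^2\mm$. Since $\eta$ is arbitrary, \eqref{eq:smooth} holds a.e.

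Apply it to a countable dense family of linear combinations of the coordinates of a Cheeger chart. This shows that $|\cdot|_x^2$ is differentiable for a.e.\ $x$. By Theorem \ref{thm:maps}, the members of $\mathcal S(K,N,\omega)$ are essentially non-branching.

Conversely, let $\mathcal C$ be a stable class of essentially non-branching $\CD(K,N)$ spaces. Let $\mathcal N$ be the set of finite dimensional normed spaces, up to isometry, which are the image of a member of $\mathcal C$ under a submetry. They are strictly convex by Lemma \ref{le:sub}.

The unit ball of any $E\in\mathcal N$ is covered by $C(K,N)$ balls of radius $1/2$, so $\dim E$ is bounded. By (A), the stability of $\mathcal C$ and the Arzel\`a--Ascoli theorem, submetries pass to the limit and $\mathcal N$ is closed for the Banach--Mazur distance. Hence $\mathcal N$ is compact.

The functions $E\mapsto\omega_E(\eps)$ of \eqref{eq:omega} are continuous on $\mathcal N$ and decrease to $0$ as $\eps\downarrow0$. By Dini's theorem, $\omega(\eps):=\sup_{E\in\mathcal N}\omega_E(\eps)$ tends to $0$.

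If $X\in\mathcal C$, its measured tangents belong to $\mathcal C$. By (B), $T_xX\in\mathcal N$ for a.e.\ $x$. So \eqref{eq:smooth} holds with $\omega_\eps\equiv\omega(\eps)$, and integrating it gives $X\in\mathcal S(K,N,\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tangent}]
Measured tangents of $X$ are $\CD(0,N)$ spaces. By (B) and Lemma \ref{le:sub}, $T_xX$ is strictly convex for a.e.\ $x$, so Theorem \ref{thm:maps} applies.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.

\bibitem{AmbrosioICM} L. Ambrosio, \emph{Calculus, heat flow and curvature-dimension bounds in metric measure spaces}, Proceedings of the ICM 2018, Vol.~I.

\bibitem{AGMR} L. Ambrosio, N. Gigli, A. Mondino and T. Rajala, \emph{Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure}, Trans. Amer. Math. Soc. 367 (2015).

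\bibitem{AGS1} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below}, Invent. Math. 195 (2014).

\bibitem{AGS2} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem{BS} K. Bacher and K.-T. Sturm, \emph{Localization and tensorization properties of the curvature-dimension condition for metric measure spaces}, J. Funct. Anal. 259 (2010).

\bibitem{BCP} J. Bigot, E. Cazelles and N. Papadakis, \emph{Penalization of barycenters in the Wasserstein space}, SIAM J. Math. Anal. 51 (2019).

\bibitem{Brenier} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).

\bibitem{CEK} G. Carlier, K. Eichinger and A. Kroshnin, \emph{Entropic-Wasserstein barycenters: PDE characterization, regularity, and CLT}, SIAM J. Math. Anal. 53 (2021).

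\bibitem{CMil} F. Cavalletti and E. Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).

\bibitem{CM} F. Cavalletti and A. Mondino, \emph{Optimal maps in essentially non-branching spaces}, Commun. Contemp. Math. 19 (2017).

\bibitem{CMiso} F. Cavalletti and A. Mondino, \emph{Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}, Invent. Math. 208 (2017).

\bibitem{Cheeger} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem{CKS} J. Cheeger, B. Kleiner and A. Schioppa, \emph{Infinitesimal structure of differentiability spaces, and metric differentiation}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem{DS} S. Daneri and G. Savar\'e, \emph{Eulerian calculus for the displacement convexity in the Wasserstein distance}, SIAM J. Math. Anal. 40 (2008).

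\bibitem{David} G.~C. David, \emph{Lusin-type theorems for Cheeger derivatives on metric measure spaces}, Anal. Geom. Metr. Spaces 3 (2015).

\bibitem{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

\bibitem{Gigli12} N. Gigli, \emph{Optimal maps in non branching spaces with Ricci curvature bounded from below}, Geom. Funct. Anal. 22 (2012).

\bibitem{GigliMem} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).

\bibitem{GMS} N. Gigli, A. Mondino and G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem{GRS} N. Gigli, T. Rajala and K.-T. Sturm, \emph{Optimal maps and exponentiation on finite-dimensional spaces with Ricci curvature bounded from below}, J. Geom. Anal. 26 (2016). Numbering as in the arXiv version of May 2013.

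\bibitem{HL} B.-X. Han and D.-Y. Liu, \emph{On the geometry of Wasserstein barycenter II: Riemannian rigidity, essential non-branching, and Finsler models}, arXiv:2609.19564.

\bibitem{Kell} M. Kell, \emph{Transport maps, non-branching sets of geodesics and measure rigidity}, Adv. Math. 320 (2017).

\bibitem{Li} Z. Li, \emph{The globalization theorem for $\CD(K,N)$ on locally finite spaces}, Ann. Mat. Pura Appl. 203 (2024).

\bibitem{LV} J. Lott and C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).

\bibitem{Magnabosco} M. Magnabosco, \emph{Example of a highly branching CD space}, J. Geom. Anal. 32 (2022).

\bibitem{McCann} R.~J. McCann, \emph{Polar factorization of maps on Riemannian manifolds}, Geom. Funct. Anal. 11 (2001).

\bibitem{Rajala1} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).

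\bibitem{Rajala2} T. Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).

\bibitem{RS} T. Rajala and K.-T. Sturm, \emph{Non-branching geodesics and optimal maps in strong $\CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations 50 (2014).

\bibitem{Schultz} T. Schultz, \emph{Existence of optimal transport maps in very strict $\CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{Sturm} K.-T. Sturm, \emph{On the geometry of metric measure spaces I, II}, Acta Math. 196 (2006).

\end{thebibliography}

\end{document}
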